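\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Nm}{\mathbb{N}m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\wt}{\widetilde}
\def\GL{{\rm GL}}\def\SL{{\rm SL}}\def\PGL{{\rm PGL}}\def\SO{{\rm SO}}
\def\Sp{{\rm Sp}}\def\GSpin{{\rm GSpin}}\def\As{{\rm As}}\def\Sym{{\rm Sym}}
\def\Sh{{\rm Sh}}\def\sn{{\rm sn}}\def\Pf{{\rm Pf}}\def\tr{{\rm tr}}
\def\val{{\rm val}}\def\vol{{\rm vol}}\def\Hom{{\rm Hom}}\def\Res{{\rm Res}}

\begin{document}

\title[Distinguished representations for $\SO(2n+1)$]{Distinguished representations for $\SO(2n+1)$ and Tate classes}
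\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $E/F$ a quadratic extension of totally real fields, we show under a local regularity condition that a pole of the Asai $L$-function produces a non-zero Galois period on $\SO(2n+1)$, in any signature. We deduce the Tate conjecture for parts of the middle cohomology of orthogonal Shimura varieties having a Steinberg component. This extends the theorem of Harder, Langlands and Rapoport on Hilbert modular surfaces to every rank.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Prasad \cite{pra15} conjectured that, for a quadratic extension $E/F$ of local fields, the representations of $H(E)$ with an $H(F)$-invariant linear form are governed by a base change map. Anandavardhanan and Prasad \cite{ap18} verified this for generic representations of $\SL_n$. The question has a global origin. Harder, Langlands and Rapoport \cite{hlr86} introduced distinguished representations in order to prove that the Tate classes on a Hilbert modular surface which come from base change are algebraic. That is the case $H=\SO(3)$. In this paper we treat $H=\SO(2n+1)$ for every $n$.

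Let $E/F$ be a quadratic extension of totally real fields, and $\Pi$ a cohomological cuspidal representation of $\GL_{2n}(\A_E)$ of symplectic type. Theorem \ref{thm-period} says that if a quadratic twist of the Asai $L$-function of $\Pi$ has a pole, and $\Pi$ is regular at infinitely many inert places, then a descent of $\Pi$ to $\SO(V_E)$ has a non-zero twisted period over $\SO(V)$, where the signatures of $V$ can be prescribed. The main theorem, Theorem \ref{thm-tate}, applies this to Shimura varieties. In the simplest case these are irreducible quotients of a product of two domains of type $\SO(2n-1,2)$, and for $n=2$ they include the Hilbert--Siegel sixfolds of real quadratic fields. Suppose that $\Pi$ has a Steinberg component, and that its local packets at the non-split places are singletons. We prove that in the part of the cohomology cut out by the generic descent of $\Pi$, every Tate class, over every number field and for every $\ell$, is algebraic. The cycles have codimension $2n-1$, so for $n>1$ the theory of divisors does not reach them.

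For $n=1$, the results of \cite{hlr86} were extended to forms with complex multiplication in \cite{mr87}, to quaternionic surfaces by the relative trace formula of \cite{jl85,fh94}, and to some Hilbert modular varieties in \cite{ram04,gh14}. In higher rank the closest work is that of Getz and Wambach \cite{gw14}. With the Tate conjecture in view, they produced Galois periods on unitary groups for representations with a supercuspidal component and satisfying further local conditions. We take from them the idea of comparing with a trace formula on a general linear group that involves one Flicker--Rallis period and one unitary period. For orthogonal groups of higher rank we know of no earlier result of either kind.

The proof has two new ingredients. The first, in \S\ref{sec-orb}, is a family of linear changes of coordinates, on hermitian matrices and on the Clifford algebra. They identify our comparison, locally over the space of invariants, with twisted endoscopy for $\GSpin(2n+1)$. The second, in \S\ref{sec-jac}, is a test function at one unramified inert place which detects $\Pi$, is elliptic, and kills all endoscopic terms. With it, and with the multipliers of \cite{blzz21}, no supercuspidal component is needed.

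We use the endoscopic classification \cite{art13,tai19}. Our theorems therefore have the same status as that classification, which after \cite{agikms} depends on the twisted weighted fundamental lemma.

\section{Preliminaries}

Throughout, $E=F(\sqrt e)$ is a quadratic extension of totally real fields, with involution $\sigma$, norm $\Nm$ and quadratic character $\eta$. Write $\A$ for the adeles of $F$, and $i'=2n+1-i$. For a quadratic space $V$ of dimension $2n+1$ over $F$ with $\SO(V_E)$ split at all finite places, put
\[H=\SO(V),\quad G=\Res_{E/F}H_E,\quad H'=\GL_{2n},\quad G'=\Res_{E/F}H'_E.\]
Quadratic characters (the trivial one is allowed) are viewed on $H'$ through $\det$, and on $H$ through the spinor norm $\sn$. All $L$-functions are partial. The twisted Asai, symmetric square and exterior square $L$-functions of unitary cuspidal representations do not vanish at $s=1$ \cite{sha81}, and
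\begin{equation}\label{eq-asai}
L(s,\Pi\times\Pi^\sigma\otimes\alpha\circ\Nm)=L(s,\Pi,\As\otimes\alpha)\,L(s,\Pi,\As\otimes\alpha\eta).
\end{equation}

From now on $\Pi$ is a unitary cuspidal representation of $G'(\A)$ such that $L(s,\Pi,\wedge^2)$ has a pole at $s=1$. We assume that it is \emph{cohomological}: its infinitesimal character at each real place is transferred from an algebraic representation of $\SO(2n+1)$. It has \emph{weight zero} if these representations are trivial. It is everywhere tempered (see \cite{car}). Call $\Pi$ \emph{regular} at a place if it is unramified there, with distinct Satake parameters.

\begin{proposition}[\cite{art13,tai19,shi24}]\label{prop-arthur}
Cuspidal representations of $G$ and of its Levi subgroups have weak transfers to general linear groups, compatible with infinitesimal characters. The discrete automorphic representations of $G(\A)$ with transfer $\Pi$ are the products $\otimes\pi_w$ with $\pi_w$ in the $L$-packet of $\Pi_w$, and each is cuspidal of multiplicity one. At a real place the packet is a discrete series packet. At a finite place it has a unique generic member, and no other member if $\Pi_w$ is unramified or a twist of the Steinberg representation.
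\end{proposition}

An isobaric representation of $G'(\A)$ is determined by its components at almost all split places \cite{ram18}. Hence no representation of $G$ or $G'$ induced from a cuspidal representation of a proper Levi subgroup has the Satake parameters of $\Pi$ at almost all split places. So the following applies to both groups.

\begin{proposition}[{\cite[Theorem 3.6]{blzz21}}]\label{prop-mult}
Fix a level at which $\Pi$ (respectively, a descent of $\Pi$) has fixed vectors, and a set $\mathcal P$ of almost all split places, at which the level is hyperspecial. There is a multiplier $\mu=\sum_j\mu_j\otimes h_j$ of the Schwartz algebra of this level, with value $1$ at $\Pi$, such that every $\mu\star\varphi$ maps the $L^2$-space with trivial central character into the sum of the cuspidal representations with transfer $\Pi$. Here the $h_j$ are spherical Hecke operators at $\mathcal P$, and the $\mu_j$ are holomorphic functions of the infinitesimal character, of polynomial growth on vertical strips.
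\end{proposition}

Until the end of \S\ref{sec-global}, $\alpha$ is a quadratic Hecke character of $F$ such that $L(s,\Pi,\As\otimes\alpha)$ has a pole at $s=1$. By \eqref{eq-asai}, $\Pi^\sigma\cong\Pi\otimes\alpha\circ\Nm$. As $\alpha\circ\Nm$ is trivial on $\A^\times$, it equals $\nu^\sigma/\nu$ for a unitary Hecke character $\nu$ of $E$. Put $\omega=\alpha\cdot\nu|_{\A^\times}$, so that $\omega\circ\Nm=\nu^2$. The representation $\Pi_1=\Pi\otimes\nu$ is $\sigma$-invariant, hence is the base change of a cuspidal $\Pi_0$ \cite{ac89}, and
\[L(s,\Pi,\As\otimes\alpha)=L(s,\Pi_0,\Sym^2\otimes\omega^{-1})\,L(s,\Pi_0,\wedge^2\otimes\eta\omega^{-1}).\]
The first factor has no pole at $1$, since otherwise $L(s,\Pi,\Sym^2)$ would have one. Therefore
\begin{equation}\label{eq-dual}
\Pi_0\cong\Pi_0^\vee\otimes\omega\eta .
\end{equation}

By Flicker \cite{fli}, the period $\int\phi(h)\alpha(h)\,dh$ over $\A^\times H'(F)\backslash H'(\A)$ is non-zero on $\Pi$, and is a product of local linear forms $\beta_v$.

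Let $Y$ be the variety of invertible hermitian matrices of size $2n$, with the action $g\cdot y=gy\,{}^t\sigma(g)$. For a function $\Phi$ on $Y(\A)$ put
\[(g\Phi)(y)=\nu(\det g)^{-1}\Phi(g^{-1}\cdot y),\qquad \Theta_\Phi(g)=\int_{\A_E^\times/E^\times}\sum_{y\in Y(F)}(zg\Phi)(y)\,dz .\]
The inner product of $\Theta_\Phi$ with a cusp form unfolds to unitary periods. Their factorization, due to Jacquet and to Feigon, Lapid and Offen, takes the following form; see \cite[Theorem 10.2]{flo12} for (1), and \cite[\S\S4--7]{flo12}, \cite{off07} for (2).

\begin{proposition}\label{prop-flo}
There are non-zero equivariant maps $\kappa_v:C_c^\infty(Y(F_v))\to\Pi_v$, which for almost all $v$ send the characteristic function of the integral points to the spherical vector, with the following properties.
\begin{enumerate}
\item If $\Phi=\otimes\Phi_v$ is supported on the $G'(\A)$-orbit of a rational point, the projection of $\Theta_\Phi$ to $\Pi$ is a non-zero constant times $\otimes\kappa_v(\Phi_v)$.
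\item Let $v$ be inert, and $\Pi_{0,v}$ unramified with Satake parameters $x_1,\dots,x_{2n}$, in any order, whose squares are distinct. Realize $\Pi_{1,v}$ as induced from the character $\zeta(t)=\prod x_i^{2\val\, t_i}$ of the lower triangular Borel subgroup $B^-$. If $\Phi$ is supported on the $B^-$-orbit of a diagonal matrix, then $\kappa_v(\Phi)(1)=\int\Phi(y)p(y)\,dy$. Here $p$ is invariant under the unipotent radical of $B^-$, and on diagonal matrices
\[p(d)=C\prod_i\big((-1)^ix_i\big)^{\val\, d_i}|d_i|^{\,i-n-1/2},\]
where $C\neq0$ depends only on $\eta(\det d)$.
\end{enumerate}
\end{proposition}

We put $I_v=\beta_v\circ\kappa_v$. Since $\Pi_v$ is irreducible, $I_v\neq0$.

\section{Matching of orbital integrals}\label{sec-orb}

Let $X=\{x\in G\mid x\sigma(x)=1\}$. The even Clifford algebra of $V$ is $\bigoplus C_k$ with $C_k\cong\wedge^{2k}V$. Its main anti-involution $*$ is $(-1)^k$ on $C_k$, and $\sn(s)=ss^*$ on $\GSpin(V)$. Write $t(s)$ for the component of $s$ in $C_0$. Put
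\[\wt X=\{s\in\GSpin(V_E)\mid\sigma(s)=s^*\}.\]
By Hilbert's Theorem 90 this is a $\mathbb G_m$-torsor over $X$. A test function $f$ on $\wt X(F_v)$ is smooth, compactly supported modulo $F_v^\times$, and satisfies $f(\lambda s)=\omega(\lambda)^{-1}f(s)$. The formula
\[(gf)(s)=\nu(\sn\, g)^{-1}f\big(g^{-1}s\,\sigma(g^{-1})^*\big)\]
defines an action of $\GSpin(V_{E_v})$, which factors through $G(F_v)$ because $\omega\circ\Nm=\nu^2$. At almost all places there are \emph{basic functions}. These are the characteristic function of the integral points of $Y$, and the test function equal to $1$ on the integral points of $\wt X$ and to $0$ outside their $F_v^\times$-translates.

Write $y\in Y$ as $S+\sqrt eA$, with $S$ symmetric and $A$ alternating over the base field, and put $u(y)=-y\,{}^ty^{-1}$. The \emph{invariant} of $y$ is the characteristic polynomial $\chi$ of $u(y)$. The invariant of $x\in X$ is its characteristic polynomial with the factor for the eigenvalue $1$ removed once. In both cases $\chi$ is a monic palindromic polynomial of degree $2n$ over the base field. Call it \emph{regular} if it is separable, and denote its fibers by $Y_\chi$ and $X_\chi$.

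Let $\chi$ be regular over $k=F$ or $F_v$. Then $\pm1$ is not a root, and $u(y)$ and $x$ have the form $(\sqrt e+Z)(\sqrt e-Z)^{-1}$, with $Z=SA^{-1}$ in a symplectic Lie algebra, respectively $Z\in\mathfrak{so}(V)$. The non-zero eigenvalues of $Z$ are the roots of an even polynomial $P$ depending only on $\chi$. Let $L=k[z]/P$, with involution $z\mapsto-z$, fixed algebra $L^+$, and norm one torus $T_\chi$. The classification of regular elements in classical Lie algebras gives the following.

\begin{lemma}\label{lem-orbits}
The stabilizers in $H'$ and $H$ of the points of $Y_\chi$ and $X_\chi$ are $T_\chi$. The $H'(k)$-orbits in $Y_\chi(k)$ form a torsor under $H^1(k,T_\chi)=(L^+)^\times/N_{L/L^+}L^\times$. The $H(k)$-orbits in $X_\chi(k)$ correspond to those $b$ in this group for which $V_b\cong V$. Here $V_b$ is the form $\tr(bl\bar l)$ on $L$, plus the line that gives it the discriminant of $V$. For $k$ local, the Hasse invariants of $V_b$ and $V_1$ differ by the product of the norm residue symbols of $b$.
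\end{lemma}

On regular elements $A$ is invertible and $t(s)\ne0$. Put
\[\Phi^\flat(y)=\Phi(y)\,\omega(\Pf A),\qquad f^\flat(x)=f(s_x),\]
where $\Pf$ is the Pfaffian and $s_x$ is the lift of $x$ with $t(s_x)=1$. By orbital integrals of $\Phi$ and $f$ we mean those of $\Phi^\flat$ and $f^\flat$, under $H'(F_v)$ and $H(F_v)$. We use the same measure on $T_\chi(F_v)$ for both, and give hyperspecial subgroups volume $1$. Let $\cO_\chi$ denote the sum of the orbital integrals over all orbits with invariant $\chi$. We say that $\Phi$ and $f$ \emph{match} if $\cO_\chi(\Phi)=\cO_\chi(f)$ for every regular $\chi$.

These local definitions make sense for $e=1$ and any unitary character $\omega$ of $F_v^\times$. In that case $Y=\GL_{2n}$ and $\wt X=\GSpin(V)$.

\begin{lemma}\label{lem-split}
Let $e=1$, $v$ finite, and $H$ split at $v$. Every $\Phi$ has a matching $f$. If $v$ is odd, $\omega$ is unramified and $V$ has a self-dual lattice, the basic functions match.
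\end{lemma}

\begin{proof}
Let $h\in\GL_{2n}$ act on $\GL_{2n}\times\GL_1$ by $(y,\lambda)\mapsto(hy\,{}^th,\lambda\det h^{-1})$. This twisted space has $\GSpin(2n+1)$ as its principal endoscopic group, and the transfer factor is $1$ (see \cite{bww}). Take $y=\delta J$, with $\delta$ diagonal and $J$ antidiagonal alternating of Pfaffian $1$. The norm of $(y,\lambda)$ is the element $s$ whose eigenvalues on the spin representation are $\lambda\prod_{i\le n}\delta_{j_i}$, with $j_i\in\{i,i'\}$. Thus $s$ and $y$ have the same invariant, with roots $\delta_i/\delta_{i'}$, and
\[t(s)=\lambda\prod_{i\le n}\frac{\delta_i+\delta_{i'}}2=\lambda\,\Pf A .\]
Now take the transfer theorem and the fundamental lemma \cite{wal08,ngo10,lmw18}, and integrate over the central $\GL_1$ against $\omega$. They give a transfer $f$ of $\Phi(y)\omega(\lambda)^{-1}$. At the elements with $t(s)=1$, the transfer identity reads $\cO_\chi(\Phi)=\cO_\chi(f)$.
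\end{proof}

We return to a general $e$. For $c\in F_v^\times$ put $a=c+\sqrt e$, $\bar a=c-\sqrt e$, and
\[m_c(u)=(au+\bar a)(\bar au+a)^{-1},\qquad \Delta_c(\chi)=\det\frac{\bar au+a}{2c},\]
where $u$ has characteristic polynomial $\chi$. The map $m_c$ commutes with inversion and fixes $\pm1$. It identifies the set of invariants with $\Delta_c\neq0$ with an open set of invariants. Define two linear isomorphisms, from hermitian matrices to matrices over $F_v$ and from $\bigoplus\sqrt e^{\,k}C_k$ to $\bigoplus C_k$, by
\[y_c=A+S/c,\qquad \Big(\sum s_k\Big)_c=\sum(\sqrt e/c)^ks_k .\]

\begin{lemma}\label{lem-chart}
Over the set $\Delta_c\ne0$, these maps identify $Y$ and $\wt X$ with the open parts of $\GL_{2n}$ and $\GSpin(V)$ lying over its image. They are equivariant for $H'$ and $H$, preserve $A$ and $t$, and change invariants by $m_c$. Moreover
\[\det y_c=e^{-n}\Delta_c(\chi)\det y,\qquad \sn(s_c)=\Delta_c(\chi)\,\sn(s).\]
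\end{lemma}

\begin{proof}
Equivariance and the preservation of $A$ and $t$ are clear. With $u=u(y)$ we have
\[2c\sqrt e\;y_c=-(au+\bar a)\,{}^ty,\qquad 2c\sqrt e\;{}^ty_c=(\bar au+a)\,{}^ty .\]
This gives $-y_c\,{}^ty_c^{-1}=m_c(u)$ and the formula for the determinant.

For $\wt X$ we work over an algebraic closure. By equivariance and density, we may take $s=t\prod_{i\le n}(1+z_i\epsilon_i/\sqrt e)$ in a maximal torus. Here the $\epsilon_i\in C_1$ belong to orthogonal planes, and $\epsilon_i^2=1$. Then $s_c=t\prod(1+z_i\epsilon_i/c)$. So the eigenvalue $x_i=(\sqrt e+z_i)/(\sqrt e-z_i)$ is replaced by $(c+z_i)/(c-z_i)=m_c(x_i)$, and
\[\frac{\sn(s_c)}{\sn(s)}=\prod_i\frac{1-z_i^2/c^2}{1-z_i^2/e}=\Delta_c(\chi).\]
Since $\GSpin(V)$ is closed in the units of the Clifford algebra, $s_c$ belongs to it whenever $\Delta_c\neq0$. The inverse maps are handled in the same way, with $c$ and $\sqrt e$ interchanged.
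\end{proof}

\begin{proposition}\label{prop-transfer}
Let $v$ be a finite place, not split in $E$, at which $H$ is split. Every $\Phi$ has a matching $f$. For almost all such $v$ the basic functions match.
\end{proposition}

\begin{proof}
The condition $\Delta_c(\chi)=0$ says that $-a/\bar a$ is a root of $\chi$, so it holds for at most $2n$ values of $c$. By a partition of unity on the space of invariants, we may assume that $\Phi$ is supported over a compact open set $U$ on which one $\Delta_c$ does not vanish. Move $\Phi$ to $\GL_{2n}$ by Lemma \ref{lem-chart} and transfer it by Lemma \ref{lem-split}. Cut the result off to the part over the image of $U$, and move it back to $\wt X$.

For the basic functions, both sides vanish unless $\chi$ is integral. Suppose that it is, that $2e$ is a unit, and that the residue field has more than $2n+1$ elements. The same count in the residue field gives a unit $c$ for which $\Delta_c(\chi)$ is a unit. By Lemma \ref{lem-chart}, the maps $y\mapsto y_c$ and $s\mapsto s_c$ are then bijections on the integral points with invariant $\chi$. Now apply Lemma \ref{lem-split}.
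\end{proof}

Next let $v$ split as $w,w'$. Projection to $E_w$ identifies $Y$ with $\GL_{2n}$ and $\wt X$ with $\GSpin(V)$, and $\omega_v=\nu_w^2$. The functions
\[\Phi^\natural=\Phi\cdot\nu_w\circ\det,\qquad f^\natural=f\cdot\nu_w\circ\sn\]
are compactly supported on $\GL_{2n}(F_v)$ and $H(F_v)$. The groups at $w$ act on them by left translation, and the groups at $w'$ by right translation twisted by $\alpha$. By Schur's lemma, $I_v(\Phi)$ is a non-zero multiple of the twisted trace of $\Phi^\natural$ on $\Pi_w$.

When $e=1$, both $\det y/(\Pf A)^2$ and $\sn(s)/t(s)^2$ equal $\det(1+Z)$. Hence $\Phi$ and $f$ match if and only if $f^\natural$ is a transfer of $\Phi^\natural$ from twisted $\GL_{2n}$ to $\SO(2n+1)$, up to a constant which is $1$ for almost all $v$. We record three consequences.

\begin{enumerate}
\item[(a)] At a finite place where $H$ is split, every $f$ has a matching $\Phi$. Moreover $I_v(\Phi)$ is a non-zero multiple of the sum of the traces of $f^\natural$ on the packet of $\Pi_w$ \cite[Corollary 2.1.2, Theorem 2.2.1]{art13}.
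\item[(b)] Let $\mathbf b$ be the surjection from the spherical Hecke algebra of $G'$ to that of $G$ given by $\Sp_{2n}\subset\GL_{2n}$. For almost all split $v$, the translates of the basic functions by $h$ and $\mathbf b(h)$ match \cite{lmw18}.
\item[(c)] At a real place, let $\Phi^\natural$ be a $K$-finite twisted pseudo-coefficient of $\Pi_w$. Let $f^\natural$ be a suitable multiple of the sum of $K$-finite pseudo-coefficients of its packet. Then $I_v(\Phi)\neq0$, and $\Phi$ and $f$ match. Indeed, both stable orbital integrals vanish off the elliptic set, and on it they are multiples of the same finite dimensional character; see \cite[Th\'eor\`eme D and \S2]{cc09} and \cite[\S5]{art89}.
\end{enumerate}

From now on the archimedean test functions are those of (c). Multipliers act on them, since by the Dixmier--Malliavin theorem they are finite sums of convolutions. The result is a Schwartz function.

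\begin{lemma}\label{lem-arch}
Let $\Psi$ be $\Phi_\infty$ or $f_\infty$, and let $\mu_j$ be as in Proposition \ref{prop-mult}. The regular orbital integrals of $\mu_j\star\Psi$ are those of $\Psi$ multiplied by $\mu_j(\Pi_\infty)$.
\end{lemma}

\begin{proof}
We view $\Psi$ on $\GL_{2n}(F_\infty)$ or $H(F_\infty)$ by means of $\natural$. Then $\mu_j$ multiplies its operator valued Fourier transform by $m(\lambda)=\mu_j(\lambda,\lambda)$, where $\lambda$ is the infinitesimal character. The (twisted) tempered traces of $\Psi$ vanish except at one value $\lambda_0$, and $m(\lambda_0)=\mu_j(\Pi_\infty)$.

Cut off the inverse Fourier transform of $m$ smoothly and invariantly at radius $k$. We obtain Paley--Wiener multipliers $m_k$ which tend to $m$ on every vertical strip, with all derivatives and with polynomial weights. By \cite{art83}, $m_k\star\Psi$ has compact support. All (twisted) tempered traces of $m_k\star\Psi-m_k(\lambda_0)\Psi$ vanish, and hence so do its regular orbital integrals \cite[Th\'eor\`eme 5.5]{wal12}.

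As $\Psi$ is $K$-finite, its Fourier transform is supported on finitely many families of tempered representations, whose infinitesimal characters lie in one strip. By Harish-Chandra's theory of wave packets, $m_k\star\Psi\to m\star\Psi$ in the Harish-Chandra Schwartz space. Regular (twisted) orbital integrals are continuous on that space, and the lemma follows.
\end{proof}

\section{Distinction and Jacquet modules}\label{sec-jac}

Call a local test function \emph{stable elliptic} if it is supported on regular elements with $T_\chi$ anisotropic, and its orbital integrals depend only on $\chi$. The next proposition uses Casselman's canonical lifting \cite{cas}, much as in the work of Kato and Takano \cite{kt08}.

\begin{proposition}\label{prop-aux}
Let $v$ be an odd inert place at which $\nu$, $\alpha$ and $\Pi_0$ are unramified and $\Pi$ is regular, and let $\varepsilon=\pm1$. There is a stable elliptic $\Phi$, supported where $\eta(\det y)=\varepsilon$, with $I_v(\Phi)\ne0$.
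\end{proposition}

\begin{proof}
We drop $v$. We let $G'$ act on functions without the twist by $\nu$, so that $\kappa$ takes values in $\Pi_1$ and $\beta$ is $(H',\omega)$-equivariant. Let $\varpi$ be a uniformizer of $F$. By \eqref{eq-dual}, $x\mapsto-\omega(\varpi)/x$ permutes the Satake parameters of $\Pi_0$. It has an even number of fixed points, and these have equal squares. So by regularity it has none, and we can order the parameters so that
\begin{equation}\label{eq-pair}
x_ix_{i'}=-\omega(\varpi).
\end{equation}

Let $w$ be the antidiagonal permutation matrix, and choose $\xi\in\GL_{2n}(O_E)$ with $\sigma(\xi)=w\xi$. Translating by $\xi$, we may take
\[H'=\{g\mid w\sigma(g)w=g\},\qquad u(y)=-y\,(w\sigma(y)w)^{-1}.\]
Let $T$ be the diagonal torus, $T_0$ its maximal compact subgroup, and $B=TU$ the upper triangular Borel subgroup. Then $BH'$ is open, and $B\cap H'=T\cap H'$. Let $K_m$ be the principal congruence subgroups of $\GL_{2n}(O_E)$, and put $K=T_0K_1$ and $K_H=K\cap H'$. One has $K_m=(K_m\cap H')(K_m\cap B)$ for $m\geq 1$.

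\emph{Step 1: the test functions.} Let $d\in Y$ be diagonal with strictly increasing valuations. We claim that
\begin{equation}\label{eq-wave}
K\cdot d=(K\cap B^-)\cdot d=K_HT_0\cdot d .
\end{equation}
If $g\in U\cap K_m$, then $g\cdot d=kd$ with $k\equiv g$ modulo $K_{m+1}$. The triangular decomposition of this hermitian matrix shows that $g\cdot d\in(B^-\cap K_{m+1})\cdot d$. The case $m=1$ gives the first equality. Iterating, with $K_m=(K_m\cap H')(K_m\cap B)$ at each stage, gives the second.

The eigenvalues $-d_i/d_{i'}$ of $u(d)$ have distinct non-zero valuations. So $K\cdot d$ consists of regular elements whose stabilizer is a product of $n$ copies of the norm one group of $E$. Also $|\Pf A|$ is constant on $K\cdot d$.

Suppose now that consecutive valuations differ by at least $2$. For $s\in\{0,1\}^n$, let $d^s$ be obtained by multiplying $d_i$ and $d_{i'}$ by $\varpi^{s_i}$. This preserves $u(d)$ and $\eta(\det d)$, and multiplies $\Pf A$ by $\varpi^{|s|}$, where $|s|=\sum s_i$. It also preserves $\vol(K\cdot d)$, since in triangular coordinates the invariant measure of $Y$ has density $\prod|d_i|^{i'-i}$. Let $\mathbf 1_d$ be the characteristic function of $K\cdot d$ divided by its volume, and put
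\[\Phi_d=\sum_s\omega(\varpi)^{-|s|}\,\mathbf 1_{d^s}.\]
Then $\Phi_d^\flat$ is a constant on the union of the sets $K\cdot d^s$.

An element of $H'$ that carries one diagonal matrix with increasing valuations to another is itself diagonal, as one sees by applying $u$. It therefore multiplies the entries $i$ and $i'$ by the same norm. So for $d'\in T_0\cdot d$ the elements $(d')^s$ are pairwise inequivalent, and by Lemma \ref{lem-orbits} they represent all $2^n$ orbits with their invariant. For the same reason and by \eqref{eq-wave}, $h\cdot(d')^s$ lies in the support of $\Phi_d$ exactly when $h\in K_H$. Hence $\Phi_d$ is stable elliptic. We fix such a $d$ with $\eta(\det d)=\varepsilon$.

\emph{Step 2: Hecke operators.} For $t\in T$ with weakly increasing valuations, let $\mathsf T_t$ act on $K$-fixed vectors by applying $t$ and averaging over $K$. These operators commute, and $\mathsf T_t\mathsf T_{t'}=\mathsf T_{tt'}$. Since $t(K\cap B^-)t^{-1}\subset K$, equation \eqref{eq-wave} gives $\mathsf T_t\Phi_d=\Phi_{t\cdot d}$. So it suffices to find $t$ with $\beta(\mathsf T_t\phi)\neq0$, where $\phi=\kappa(\Phi_d)$.

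By the canonical lifting, the part of $\Pi_1^K$ on which the $\mathsf T_t$ are invertible is the Jacquet module for $B^-$. By regularity this module is a sum of distinct characters. The generalized eigenspace for $\zeta\delta_{B^-}^{1/2}$ is therefore a line, and the projector onto it is a linear combination of the $\mathsf T_t$. It remains to show that $\phi$ has non-zero projection on this line, and that $\beta$ is non-zero on it.

\emph{Step 3: the projection.} Realize $\Pi_1$ as induced from $B^-$. Evaluation at $1$ is an eigenfunctional with eigenvalue $\zeta\delta_{B^-}^{1/2}$. Since $i+i'$ is odd, Proposition \ref{prop-flo} and \eqref{eq-pair} give $p(d^s)=\omega(\varpi)^{|s|}p(d)$. By \eqref{eq-wave}, $\phi(1)=2^np(d)\ne0$.

\emph{Step 4: the linear form.} Realize $\Pi_1$ as induced from the character $\zeta$ of $B$. The line is spanned by the function $\phi_K$ supported on $BK=BK_H$ and equal to $1$ on $K$. The double cosets $B\backslash G'/H'$ correspond to involutions $\iota$ of $\{1,\dots,2n\}$, and the open one to $i\mapsto i'$. A double coset can support an $(H',\omega)$-equivariant form only if $x_i^2x_{\iota(i)}^2=\omega(\varpi)^2$ for all $i$ \cite[\S\S13--14]{jlr99}. By \eqref{eq-pair} and regularity, only the open one does. So on functions supported in $BH'$, the form $\beta$ is a non-zero multiple of integration against $\omega^{-1}$ over $(T\cap H')\backslash H'$. In particular $\beta(\phi_K)\neq0$.
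\end{proof}

\section{Distinction for $(\SO(V_E),\SO(V))$}\label{sec-global}

Fix a place $v_0$ as in Proposition \ref{prop-aux}. For an adelic test function $f$ put $\Theta_f(g)=\sum_{x\in X(F)}(gf)(s)$, where $s$ is any rational lift of $x$. Define
\[I(\Phi)=\int_{H'(F)\backslash H'(\A)}\sum_{y\in Y(F)}(h\Phi)(y)\,\alpha(h)\,dh,\qquad
J(f)=\int_{H(F)\backslash H(\A)}\Theta_f(h)\,\alpha(h)\,dh .\]

\begin{proposition}\label{prop-geom}
Let $\Phi=\otimes\Phi_v$ and $f=\otimes f_v$ be Schwartz at infinity and stable elliptic at $v_0$. Then $I(\Phi)$ and $J(f)$ converge absolutely, and there are constants $c(\chi)$ such that
\[I(\Phi)=\sum_\chi c(\chi)\prod_v\cO_\chi(\Phi_v),\qquad J(f)=2\sum_\chi c(\chi)\prod_v\cO_\chi(f_v).\]
The sums run over the regular $\chi$ over $F$ with $T_\chi$ anisotropic at $v_0$.
\end{proposition}

\begin{proof}
Only such $\chi$ contribute. Since $\omega=\alpha\nu$ on $\A^\times$ and $\omega$ is trivial on $F^\times$, the integrands are $\sum_y\Phi^\flat(h^{-1}\cdot y)$ and $\sum_xf^\flat(h^{-1}xh)$.

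For convergence, embed $Y$ (by $y\mapsto(y,y^{-1})$) and $X$ as closed subvarieties of linear representations. A contributing point has no limit under a non-trivial rational cocharacter, because the limit would lie in the same fiber and have an isotropic stabilizer. So its weights for a maximal split torus contain $0$ in the interior of their convex hull. Write an element of a Siegel set as $ak$, with $a$ in the archimedean split component and $k$ in a fixed compact set. The contributing points lie in a fixed lattice, so $\|a^{-1}\cdot y\|\gg\|a\|^\epsilon$ for some $\epsilon>0$. Also $\|a^{-1}\cdot y\|\gg\|a\|^{-C}\|y\|$ for some $C$. Hence the sum of absolute values decreases faster than any power of $\|a\|$. The same argument applies to $X$.

We may now unfold. The contribution of $\chi$ is $\vol(T_\chi(F)\backslash T_\chi(\A))$ times the sum of the adelic orbital integrals over the rational orbits. Let $r$ be the number of fields in $L^+$. Class field theory gives an exact sequence
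\[0\to H^1(F,T_\chi)\to\bigoplus_vH^1(F_v,T_\chi)\to(\Z/2)^r\to0,\]
and $H^1(F_{v_0},T_\chi)$ maps onto $(\Z/2)^r$ because $T_\chi$ is anisotropic at $v_0$.

For $Y$, the adelic orbits form a torsor under the middle group. The orbital integrals are invariant under $H^1(F_{v_0},T_\chi)$. So the sum over the rational orbits is $2^{-r}$ times the sum over all adelic orbits, and the latter is $\prod_v\cO_\chi(\Phi_v)$.

For $X$, the adelic orbits are the $(b_v)$ with $V_{b_v}\cong V$ over each $F_v$. By Hasse--Minkowski, the rational orbits are those with trivial image in $(\Z/2)^r$. By Lemma \ref{lem-orbits} and the product formula for Hasse invariants, the image of any adelic orbit lies in the subgroup of elements with sum zero. The allowed $b_{v_0}$ form a coset of the sum zero subgroup of $H^1(F_{v_0},T_\chi)$, which maps onto that subgroup. So the factor is $2^{1-r}$ in place of $2^{-r}$.
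\end{proof}

\begin{theorem}\label{thm-period}
Let $\Pi$ be a cohomological cuspidal representation of $\GL_{2n}(\A_E)$ of symplectic type, regular at infinitely many inert places. Let $\alpha$ be a quadratic Hecke character of $F$ such that $L(s,\Pi,\As\otimes\alpha)$ has a pole at $s=1$. For any choice of signatures at the real places of $F$, there are a quadratic space $V$ of dimension $2n+1$ with these signatures, with $\SO(V_E)$ split at all finite places, and a cuspidal representation $\pi$ of $\SO(V_E)(\A_E)$, such that:
\begin{enumerate}
\item $\pi$ has transfer $\Pi$, and is generic at all finite places split over $F$;
\item for some $\phi\in\pi$,
\[\int_{\SO(V)(F)\backslash\SO(V)(\A)}\phi(h)\,\alpha(\sn\, h)\,dh\neq0 .\]
\end{enumerate}
\end{theorem}

\begin{proof}
Choose $v_0$ as above. Choose $V$ with the given signatures and with $H$ split at all finite places other than $v_0$; the product formula determines the Hasse invariant at $v_0$. As $v_0$ is inert, $\SO(V_E)$ is split at all finite places.

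Outside a large finite set $\Sigma$ of places we take the basic functions. In $\Sigma$ we choose matching pairs with $I_v(\Phi_v)\neq0$, as follows.
\begin{itemize}
\item At a real place, use (c).
\item At a finite split place, choose $f_v^\natural$ with trace $1$ on the generic member of the packet and acting by zero on the other members, and use (a).
\item At a non-split place $v\neq v_0$, choose $\Phi_v$ with $I_v(\Phi_v)\ne0$, supported where $\eta_v(\det y)$ has a constant value $\varepsilon_v$, and use Proposition \ref{prop-transfer}.
\item At $v_0$, use Proposition \ref{prop-aux} with $\varepsilon=\prod_{v\ne v_0}\varepsilon_v$.
\end{itemize}
A stable elliptic $f_{v_0}$ matching $\Phi_{v_0}$ exists. Indeed, every $\chi$ with $T_\chi$ anisotropic occurs in $X(F_{v_0})$ by Lemma \ref{lem-orbits}, and on the regular set orbital integrals can be prescribed freely. By the choice of $\varepsilon$, the function $\Phi$ is supported on the adelic orbit of a rational hermitian matrix.

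Let $\mathcal P$ be the set of split places outside $\Sigma$. By (b) and Proposition \ref{prop-geom}, for every Hecke operator $k$ of $G'$ at $\mathcal P$,
\begin{equation}\label{eq-compare}
J(\mathbf b(k)f)=2I(k\Phi).
\end{equation}
Let $\mu'=\sum\mu_j'\otimes h_j'$ and $\mu=\sum\mu_j\otimes h_j$ be the multipliers of Proposition \ref{prop-mult} for $G'$ and $G$. Put $h'=\sum\mu'_j(\Pi_\infty)h'_j$ and $h=\sum\mu_j(\Pi_\infty)h_j$. Both have eigenvalue $1$ at $\Pi$. Choose $k$ with $\mathbf b(k)=h$, and set
\[\Phi^1=\mu'\star k\Phi,\qquad f^1=\mu\star\mathbf b(h')f .\]
By Lemma \ref{lem-arch}, these have the same regular orbital integrals as $kh'\Phi$ and $\mathbf b(kh')f$. So \eqref{eq-compare} gives
\begin{equation}\label{eq-final}
J(f^1)=2I(\Phi^1).
\end{equation}

The functions $\Theta_{\Phi^1}$ and $\Theta_{f^1}$ are finite sums of functions $R(\mu'\star\varphi)\Theta$ and $R(\mu\star\varphi)\Theta$, with $\Theta$ of moderate growth. By Proposition \ref{prop-mult}, they are orthogonal to all rapidly decreasing functions orthogonal to the cusp forms with transfer $\Pi$. In particular they are orthogonal to the pseudo-Eisenstein series, hence cuspidal and rapidly decreasing. Thus $\Theta_{\Phi^1}$ lies in $\Pi$, and $\Theta_{f^1}$ lies in a finite sum of cuspidal representations with transfer $\Pi$.

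For $z\in\A_E^\times$ we have $(z\Phi^1)^\flat(y)=(\Phi^1)^\flat(y/\Nm z)$. Scalars preserve the invariant $\chi$, so $I(z\Phi^1)=I(\Phi^1)$ by Proposition \ref{prop-geom}. Averaging over the compact group $\A_E^\times/E^\times\A^\times$, we see that $I(\Phi^1)$ is a positive multiple of the Flicker period of $\Theta_{\Phi^1}$. By Proposition \ref{prop-flo} this period is a non-zero multiple of $\prod_vI_v(\Phi_v)$, which is not zero.

By \eqref{eq-final}, the component of $\Theta_{f^1}$ in some cuspidal $\pi$ with transfer $\Pi$ has a non-zero period. Let $v=ww'$ be a finite split place. If $v\notin\Sigma$, then $\Pi_v$ is unramified and $\pi_v$ is generic. If $v\in\Sigma$, an equivariant map to $\pi_v$ is non-zero on $f_v$. Therefore $\pi_w(f_v^\natural)\neq0$, and $\pi_{w'}$ is a twist of $\pi_w^\vee$. By the choice of $f_v$, both are generic.
\end{proof}

\begin{remark}
If $\Pi$ is the base change of a symplectic representation of $\GL_{2n}(\A)$, the pole occurs for $\alpha=\eta$. The character $\eta\circ\sn$ is the one attached to $\SO(2n+1)$ in \cite{pra15}. So Theorem \ref{thm-period} is a global form of the existence part of Prasad's conjecture. The other characters $\alpha$ are needed to reach Tate classes over all number fields.
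\end{remark}

\section{Tate classes and base change}

Fix a non-empty set $D_0$ of real places of $F$, and let $D$ be the set of places of $E$ above it. We take signature $(2n-1,2)$ at $D_0$ and $(2n+1,0)$ at the other real places. Up to isomorphism, $G$ then does not depend on $V$. It defines a Shimura variety $\Sh$ of abelian type and of dimension $2m$, where $m=(2n-1)|D_0|$. Each $V$ gives a Shimura subvariety $\Sh(H)$ of dimension $m$. By \emph{Galois cycles} we mean the Hecke translates of the components of these subvarieties. They are defined over number fields.

Fix a prime $\ell$ and an isomorphism $\overline\Q_\ell\cong\C$. In this section $\Pi$ has weight zero, and is a twist of the Steinberg representation at some finite place $w_0$. For $\pi_f$ the finite part of a representation with transfer $\Pi$, put
\[H^i(\pi_f)=\Hom_{G(\A_f)}\big(\pi_f,H^i(\Sh_{\overline\Q},\overline\Q_\ell)\big).\]
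Let ${\rm Ta}(\pi_f)$ be the space of vectors in $H^{2m}(\pi_f)(m)$ fixed by an open subgroup of the Galois group.

Let $\rho$ be the semisimple representation of the Galois group $\Gamma_E$ attached to $\Pi$, of dimension $2n$ and weight $2n-1$. It satisfies local-global compatibility, including monodromy, at all finite places \cite{car}. A real place $\tau$ of $E$ transports $\rho$ to a representation $\rho^\tau$ of an open subgroup of $\Gamma_\Q$.

\begin{proposition}\label{prop-coh}
The space $H^i(\pi_f)$ is zero for $i\neq2m$. On an open subgroup of $\Gamma_\Q$, the semisimplification of $H^{2m}(\pi_f)$ is $\bigotimes_{\tau\in D}\rho^\tau$.
\end{proposition}

\begin{proof}
The Hecke eigenvalues of $\Pi$ do not come from a proper Levi subgroup. By Franke's theorem \cite{fra98}, their generalized eigenspace in $H^*(\Sh)$ is therefore cuspidal. By duality it is also their generalized eigenspace in $H^*_c(\Sh)$. The discrete series packet of $\SO(2n-1,2)$ has relative Lie algebra cohomology, for the connected maximal compact subgroup, only in degree $2n-1$, and of total dimension $2n$. By Proposition \ref{prop-arthur}, $H^*(\pi_f)$ is concentrated in degree $2m$ and has dimension $(2n)^{|D|}$.

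For the Galois action we follow Kottwitz \cite{kot92}, as adapted by Kret and Shin \cite{ks23}. Let $p$ be a large prime that splits completely in $E$. Take a Hecke operator $\varphi$ away from $p$ whose component at $w_0$ is the Euler--Poincar\'e function, multiplied by the quadratic character by which $\pi_{w_0}$ differs from the Steinberg representation. Choose the other components so that $\pi_f$ has non-zero trace and no other representation contributes to the traces below.

By \cite[Theorem 1]{ksz}, for large $j$ the trace of ${\rm Frob}_p^j\times\varphi$ on $H_c^*(\Sh)$ is a sum of elliptic stable distributions on the elliptic endoscopic groups of $G$. The Euler--Poincar\'e function transfers to zero on the proper ones \cite[\S3.9]{lab99}. So does its twist, since the spinor norm is constant on strongly regular stable classes. Only the principal term remains.

For the same reason, this term is the elliptic part of the trace formula of $G$ for $\varphi\otimes\varphi_p^{(j)}\otimes\varphi_\infty$. Here $\varphi_\infty$ is a multiple of the Euler--Poincar\'e function, and the Satake transform of $\varphi_p^{(j)}$ is $p^{jm}$ times the trace of the $j$-th power in $\bigotimes_{\tau\in D}{\rm std}$. The test function has elliptic orbital integrals only, at $w_0$ and at infinity. So this elliptic part is its trace on the discrete spectrum \cite{art89}.

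Hence, for large $j$, the trace of ${\rm Frob}_p^j$ on $H^{2m}(\pi_f)$ is a constant times its trace on $\bigotimes\rho^\tau$. The same then holds for all $j$, and $j=0$ shows that the constant is $1$. Chebotarev's theorem completes the proof.
\end{proof}

\begin{lemma}\label{lem-mono}
The identity component $\mathcal G$ of the Zariski closure of the projective image of $\rho$ is either ${\rm PSp}_{2n}$ or the image of $\SL_2$ under $\Sym^{2n-1}$. If $\rho^\sigma$ is a twist of $\rho$, then $\Pi$ is regular at infinitely many inert places.
\end{lemma}

\begin{proof}
The group $\mathcal G$ is reductive. Its Lie algebra contains a regular nilpotent element, namely the monodromy operator at $w_0$ (that of $p$-adic Hodge theory if $w_0$ divides $\ell$). As $\rho$ is essentially self-dual of even dimension, the first assertion follows from the classification in \cite[11.6]{kat88}.

If $\rho^\sigma$ is a twist of $\rho$, the projective representation extends to $\Gamma_F$ by Schur's lemma. Its image normalizes $\mathcal G$, which is its own normalizer in $\PGL_{2n}$. So the image lies in $\mathcal G$, and the image of the coset $\Gamma_F\smallsetminus\Gamma_E$ is Zariski dense there. The condition that $g^2$ have distinct eigenvalues is open and non-empty in $\mathcal G$. By Chebotarev's theorem it holds for the Frobenius elements of infinitely many inert places.
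\end{proof}

We shall impose the following condition, which is automatic when $D_0$ is a single place, and so whenever $F=\Q$.
\begin{enumerate}
\item[($*$)] If $\tau\ne\tau'$ are in $D$, and $\rho^\tau\cong\rho^{\tau'}$ on an open subgroup, then $\tau'=\tau\sigma$.
\end{enumerate}
For $n=1$ and $F=\Q$, the following theorem is contained in \cite{hlr86}.

\begin{theorem}\label{thm-tate}
Let $\Pi$ be a cuspidal representation of $\GL_{2n}(\A_E)$ of symplectic type and weight zero, which is a twist of the Steinberg representation at some finite place and satisfies $(*)$. Assume that its $L$-packet is a singleton at each finite place not split over $F$. Let $\pi_f$ be the generic representation of $G(\A_f)$ with transfer $\Pi$. Then $\dim{\rm Ta}(\pi_f)\le1$, and the following are equivalent:
\begin{enumerate}
\item ${\rm Ta}(\pi_f)\ne0$;
\item $\Pi^\sigma$ is a twist of $\Pi$ by a character of finite order;
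\item $L(s,\Pi,\As\otimes\alpha)$ has a pole at $s=1$ for some quadratic character $\alpha$.
\end{enumerate}
Further, every Tate class in the $\pi_f$-isotypic part of $H^*(\Sh_{\overline\Q},\overline\Q_\ell)$ is a linear combination of classes of Galois cycles.
\end{theorem}

\begin{proof}
Consider the Lie algebra of the Zariski closure of the image of an open subgroup of $\Gamma_\Q$ in $\prod_{\tau\in D}\PGL_{2n}$. It maps onto the simple Lie algebra $\mathfrak g$ of $\mathcal G$ in each factor. Its projection to two factors is $\mathfrak g\times\mathfrak g$ or the graph of an automorphism, which is necessarily inner. In the second case $\rho^\tau$ and $\rho^{\tau'}$ are twists of each other on an open subgroup. Comparing determinants, they are isomorphic on a smaller one.

By $(*)$ and the Goursat--Ribet lemma there are two possibilities. If $\rho^\sigma$ and $\rho$ are not isomorphic on any open subgroup, the Lie algebra is $\mathfrak g^D$, and it has no invariants in $\bigotimes\rho^\tau$. Otherwise it is $\mathfrak g^{D_0}$, each factor acting on a copy of $\rho\otimes\rho$, and the invariants form a line. By Proposition \ref{prop-coh}, $\dim{\rm Ta}(\pi_f)\leq1$, and (1) forces the second case. Since $\rho$ is irreducible on open subgroups, $\rho^\sigma$ is then a twist of $\rho$ by a character of finite order. So (1) implies (2).

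Suppose that $\Pi^\sigma\cong\Pi\otimes\psi$. By Lemma \ref{lem-mono}, $\Pi$ has no non-trivial self-twist. Taking duals and applying $\sigma$ therefore gives $\psi^2=\psi\psi^\sigma=1$. So $\psi$ is $\sigma$-invariant, and equals $\alpha\circ\Nm$ for some $\alpha$. Exactly one factor on the right of \eqref{eq-asai} has a pole at $1$, and we name $\alpha$ so that it is the first. The Asai $L$-function has real coefficients, so its twist by $\alpha^{-1}$ has a pole too. Since $\alpha^{-1}$ is $\alpha$ or $\alpha\eta$, we get $\alpha^2=1$. So (2) implies (3).

Assume (3). By Lemma \ref{lem-mono}, Theorem \ref{thm-period} applies, and gives $V$ and $\pi$ with non-zero period. The finite part of $\pi$ is $\pi_f$, because it is generic at the split places and the other packets are singletons. At a real place of $F$, with places $\tau,\tau\sigma$ above it, the period is given by a non-degenerate pairing of $\pi_\tau$ with $\pi_{\tau\sigma}$, invariant under the identity component of $H$. By Poincar\'e duality for relative Lie algebra cohomology, there are classes of middle degree for $\pi_\tau$ and $\pi_{\tau\sigma}$ whose cup product under this pairing is non-zero.

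Combining these classes with a suitable vector of $\pi_f$, we obtain a closed, rapidly decreasing $2m$-form $\Omega$ on $\Sh$. Let $\mathcal Z$ be the sum of the components of $\Sh(H)$ at a sufficiently small level, weighted by the locally constant function $\alpha\circ\sn$. The integral of $\Omega$ over $\mathcal Z$ is a non-zero multiple of the period of a vector on which the period does not vanish. The form $\Omega$ defines a class with compact support \cite{bor81}, and this integral is its pairing with the class of $\mathcal Z$. As $\pi_f$ is self-dual, the class of $\mathcal Z$ has non-zero projection to the $\pi_f$-isotypic part.

The span of the classes of Galois cycles is stable under $G(\A_f)$ and consists of Tate classes. At each level the projection to the isotypic part is given by a Hecke operator. So the span meets the isotypic part in a non-zero submodule of $\pi_f\otimes{\rm Ta}(\pi_f)$. This proves (1). Since $\dim{\rm Ta}(\pi_f)\le1$, the submodule is all of $\pi_f\otimes{\rm Ta}(\pi_f)$, which proves the last assertion.
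\end{proof}

\begin{corollary}
Let $D_0$ be a single place, so that $\Sh$ has dimension $4n-2$. Let $\Sigma$ be any non-empty finite set of finite places of $E$. The Tate conjecture holds, over every number field and for every $\ell$, for the part of the cuspidal cohomology of $\Sh$ that is a twist of the Steinberg representation at each place of $\Sigma$ and is unramified outside $\Sigma$.
\end{corollary}

\begin{proof}
A twist of the Steinberg representation lies in no local Arthur packet other than its own \cite{moe09}. By \cite{tai19}, every representation in question therefore has a cuspidal transfer $\Pi$. This $\Pi$ is a twist of the Steinberg representation at $\Sigma$ and unramified elsewhere, so all its finite packets are singletons. Now apply Theorem \ref{thm-tate}.
\end{proof}

\begin{remark}
Without the assumption on the packets at non-split places, the proof still gives the conclusion of Theorem \ref{thm-tate} for at least one $\pi_f$ with transfer $\Pi$, but does not say which. We prove nothing about the endoscopic or non-tempered parts of the cohomology.
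\end{remark}

\begin{thebibliography}{99}\small
\bibitem{ap18} U. K. Anandavardhanan, D. Prasad, \emph{Distinguished representations for ${\rm SL}(n)$}, Math. Res. Lett. 25 (2018).
\bibitem{art83} J. Arthur, \emph{A Paley--Wiener theorem for real reductive groups}, Acta Math. 150 (1983).
\bibitem{art89} J. Arthur, \emph{The $L^2$-Lefschetz numbers of Hecke operators}, Invent. Math. 97 (1989).
\bibitem{art13} J. Arthur, \emph{The endoscopic classification of representations}, AMS Colloq. Publ. 61 (2013).
\bibitem{ac89} J. Arthur, L. Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Stud. 120 (1989).
\bibitem{agikms} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez, S. W. Shin, \emph{Local intertwining relations and co-tempered $A$-parameters of classical groups}, arXiv:2410.13504.
\bibitem{bww} J. Ballmann, R. Weissauer, U. Weselmann, \emph{Remarks on the fundamental lemma for stable twisted endoscopy of classical groups}, arXiv:1302.0034.
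\bibitem{blzz21} R. Beuzart-Plessis, Y. Liu, W. Zhang, X. Zhu, \emph{Isolation of cuspidal spectrum, with application to the Gan--Gross--Prasad conjecture}, Ann. of Math. 194 (2021).
\bibitem{bor81} A. Borel, \emph{Stable real cohomology of arithmetic groups II}, Progr. Math. 14 (1981).
\bibitem{car} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012); \emph{Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory 8 (2014).
\bibitem{cas} W. Casselman, \emph{Introduction to the theory of admissible representations of $p$-adic reductive groups}, notes (1995).
\bibitem{cc09} G. Chenevier, L. Clozel, \emph{Corps de nombres peu ramifi\'es et formes automorphes autoduales}, J. Amer. Math. Soc. 22 (2009).
\bibitem{flo12} B. Feigon, E. Lapid, O. Offen, \emph{On representations distinguished by unitary groups}, Publ. Math. IH\'ES 115 (2012).
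\bibitem{fli} Y. Flicker, \emph{Twisted tensors and Euler products}, Bull. Soc. Math. France 116 (1988); \emph{On distinguished representations}, J. reine angew. Math. 418 (1991).
\bibitem{fh94} Y. Flicker, J. Hakim, \emph{Quaternionic distinguished representations}, Amer. J. Math. 116 (1994).
\bibitem{fra98} J. Franke, \emph{Harmonic analysis in weighted $L_2$-spaces}, Ann. Sci. \'ENS 31 (1998).
\bibitem{gh14} J. Getz, H. Hahn, \emph{Algebraic cycles and Tate classes on Hilbert modular varieties}, Int. J. Number Theory 10 (2014).
\bibitem{gw14} J. Getz, E. Wambach, \emph{Twisted relative trace formulae with a view towards unitary groups}, Amer. J. Math. 136 (2014).
\bibitem{hlr86} G. Harder, R. Langlands, M. Rapoport, \emph{Algebraische Zyklen auf Hilbert--Blumenthal-Fl\"achen}, J. reine angew. Math. 366 (1986).
\bibitem{jl85} H. Jacquet, K. F. Lai, \emph{A relative trace formula}, Compositio Math. 54 (1985).
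\bibitem{jlr99} H. Jacquet, E. Lapid, J. Rogawski, \emph{Periods of automorphic forms}, J. Amer. Math. Soc. 12 (1999).
\bibitem{kt08} S. Kato, K. Takano, \emph{Subrepresentation theorem for $p$-adic symmetric spaces}, IMRN (2008).
\bibitem{kat88} N. Katz, \emph{Gauss sums, Kloosterman sums, and monodromy groups}, Ann. of Math. Stud. 116 (1988).
\bibitem{ksz} M. Kisin, S. W. Shin, Y. Zhu, \emph{The stable trace formula for Shimura varieties of abelian type}, arXiv:2110.05381 (version of November 2026).
\bibitem{kot92} R. Kottwitz, \emph{On the $\lambda$-adic representations associated to some simple Shimura varieties}, Invent. Math. 108 (1992).
\bibitem{ks23} A. Kret, S. W. Shin, \emph{Galois representations for general symplectic groups}, J. Eur. Math. Soc. 25 (2023).
\bibitem{lab99} J.-P. Labesse, \emph{Cohomologie, stabilisation et changement de base}, Ast\'erisque 257 (1999).
\bibitem{lmw18} B. Lemaire, C. M\oe glin, J.-L. Waldspurger, \emph{Le lemme fondamental pour l'endoscopie tordue: r\'eduction aux \'el\'ements unit\'es}, Ann. Sci. \'ENS 51 (2018).
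\bibitem{moe09} C. M\oe glin, \emph{Comparaison des param\`etres de Langlands et des exposants \`a l'int\'erieur d'un paquet d'Arthur}, J. Lie Theory 19 (2009).
\bibitem{mr87} V. K. Murty, D. Ramakrishnan, \emph{Period relations and the Tate conjecture for Hilbert modular surfaces}, Invent. Math. 89 (1987).
\bibitem{ngo10} B. C. Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES 111 (2010).
\bibitem{off07} O. Offen, \emph{Stable relative Bessel distributions on ${\rm GL}(n)$ over a quadratic extension}, Amer. J. Math. 129 (2007).
\bibitem{pra15} D. Prasad, \emph{A `relative' local Langlands correspondence}, arXiv:1512.04347.
\bibitem{ram04} D. Ramakrishnan, \emph{Algebraic cycles on Hilbert modular fourfolds and poles of $L$-functions}, in Algebraic groups and arithmetic, TIFR (2004).
\bibitem{ram18} D. Ramakrishnan, \emph{A theorem on ${\rm GL}(n)$ \`a la Tchebotarev}, arXiv:1806.08429.
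\bibitem{sha81} F. Shahidi, \emph{On certain $L$-functions}, Amer. J. Math. 103 (1981).
\bibitem{shi24} S. W. Shin, \emph{Weak transfer from classical groups to general linear groups}, Essential Number Theory 3 (2024).
\bibitem{tai19} O. Ta\"ibi, \emph{Arthur's multiplicity formula for certain inner forms of special orthogonal and symplectic groups}, J. Eur. Math. Soc. 21 (2019).
\bibitem{wal08} J.-L. Waldspurger, \emph{L'endoscopie tordue n'est pas si tordue}, Mem. Amer. Math. Soc. 194 (2008).
\bibitem{wal12} J.-L. Waldspurger, \emph{La formule des traces locale tordue}, arXiv:1205.1100.
\end{thebibliography}

\end{document}
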